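\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb,amsmath,mathtools,esint,a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}
\usepackage[capitalise, nameinlink, noabbrev]{cleveref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\newcommand{\rcd}[2]{\mathsf{RCD}(#1,#2)}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\renewcommand{\d}{\mathrm{d}}

\begin{document}

\title[Nodal sets under lower Ricci bounds]{The size of nodal sets under lower Ricci curvature bounds}
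\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether the lower bound in Yau's conjecture on nodal sets survives when only a lower bound on the Ricci curvature is available. We prove that it holds on every compact non-collapsed $\mathsf{RCD}(K,3)$ space without boundary: an eigenfunction with eigenvalue $\lambda$ has nodal area at least $c\sqrt\lambda$, where $c$ depends only on $K$, the diameter and the volume. The singular points may be dense, and no unique continuation theorem is used. In contrast, in every sufficiently large dimension we construct closed manifolds of positive Ricci curvature and unit diameter carrying eigenfunctions for which $\lambda\to\infty$, while the ratio between nodal volume and total volume tends to zero.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background}

Some estimates for the Laplacian of a Riemannian manifold need nothing more than bounds on the dimension and, from below, on the Ricci curvature. The gradient estimate of Cheng and Yau \cite{CY} and the $L^2$ bound on the Hessian are of this kind, and both extend to $\rcd KN$ spaces, \cite{Jiang,Kell,Gigli2}. De Philippis and N\'u\~nez-Zimbr\'on \cite{DPNZ} showed that this regularity theory stops early. Gradients of harmonic functions vanish at sharp singular points, and these points can be dense already on a convex hypersurface. In particular harmonic coordinates may degenerate on a dense set. It is then natural to ask which finer properties of solutions survive the loss of regular coordinates.

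We consider the size of the nodal set $Z(u)=\{u=0\}$ of an eigenfunction, that is, of a non-zero solution of $\Delta u=-\lambda u$ with $\lambda>0$. The lower bound conjectured by Yau \cite{Yau} on a closed $N$-dimensional manifold reads
\begin{equation}\label{e:yau}
\cH^{N-1}(Z(u))\ge c\sqrt\lambda\,\vol(M).
\end{equation}
The following is known.

\begin{itemize}
\item[-]\emph{Smooth manifolds}: \eqref{e:yau} was proved for surfaces in \cite{Bru} and for analytic metrics in \cite{DF}. After partial results, among them \cite{CM,SZ}, Logunov \cite{Log} proved it for all smooth metrics. Refinements for harmonic functions are in \cite{LPS,Wang}. The proof rests on quantitative unique continuation, \cite{GL}, so the constant depends on derivatives of the metric.

\item[-]\emph{Lower Ricci bounds}: Nodal sets in singular spaces were studied in \cite{CF,DPF}. The resulting bounds are of order $\lambda^{(1-N)/2}$, up to a logarithm, which for $N=3$ is $\lambda^{-1}$. Weak unique continuation holds on $\rcd K2$ spaces and strong unique continuation fails on an $\rcd K4$ space, \cite{DZ}; see also \cite{Violo}. We know of no unique continuation theorem for $\rcd K3$ spaces.
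\end{itemize}

\subsection*{Main results}
We address two questions.

\begin{enumerate}[label=(Q.\arabic*)]
\item\label{q:1} \emph{Does \eqref{e:yau} hold on non-collapsed $\rcd KN$ spaces?}
\item\label{q:2} \emph{Can the constant in \eqref{e:yau} be taken to depend only on the dimension, the diameter and a lower bound on the Ricci curvature?}
\end{enumerate}

Our first result answers \ref{q:1} positively in dimension three, in the absence of boundary. Recall from \cite{DPG} that an $\rcd K3$ space is \emph{non-collapsed} if its measure is $\cH^3$, and that it is \emph{without boundary} if no tangent cone is a half-space.

\begin{thm}\label{thm-main}
There is an absolute constant $c>0$ with the following property. Let $(X,d,\cH^3)$ be an $\rcd K3$ space without boundary, with $\diam(X)\le D$ and $\cH^3(X)\ge v>0$. Then every eigenfunction $u$ with eigenvalue $\lambda\ge\lambda_0(K,D,v)$ satisfies
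\[
\Per(\{u>0\})\ge c\sqrt\lambda\,\cH^3(X)\qquad\text{and}\qquad \cH^2(Z(u))\ge c\sqrt\lambda\,\cH^3(X).
\]
\end{thm}

Flat tori show that the order $\sqrt\lambda$ is optimal. The theorem applies to compact non-collapsed limits of closed three-manifolds with Ricci curvature bounded below. It also applies to closed three-dimensional Alexandrov spaces, including the convex hypersurfaces of $\mathbb R^4$ with dense sharp points used in \cite{DPNZ}. It yields the following a priori estimate, which to our knowledge is new for smooth manifolds too, even under a lower bound on the sectional curvature.

\begin{cor}\label{cor-main}
For $X$ as in \cref{thm-main}, every eigenfunction satisfies $\cH^2(Z(u))\ge c(K,D,v)\sqrt\lambda$.
\end{cor}

The answer to \ref{q:2} is negative. In large dimension there is not even a positive lower bound independent of $\lambda$.

\begin{thm}\label{thm-counter}
There are absolute constants $N_0$ and $c>0$ such that for every $N\ge N_0$ there exist closed $N$-dimensional Riemannian manifolds $M_k$ with $\Ric>0$ and $\diam(M_k)=1$, and eigenfunctions $u_k$ with eigenvalues $\lambda_k\to\infty$, for which
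\[
\cH^{N-1}(Z(u_k))\le \lambda_k^{-c\sqrt N}\vol(M_k).
\]
\end{thm}

Thus any estimate that is uniform over $\rcd KN$ spaces of unit mass must lose a power of $\lambda$ which is unbounded in $N$. The manifolds $M_k$ collapse, and we have not tried to optimize $N_0$. We do not settle \ref{q:1} for $N\ge4$, nor do we produce a single space on which \eqref{e:yau} fails.

Here is the idea of the proof of \cref{thm-main}. As in \cite{Log,LPS}, we show that a ball on which $u$ grows fast contains many smaller balls close to $Z(u)$. Monotonicity of the frequency is not available. However, most balls of radius $\lambda^{-1/2}$ have Euclidean volume up to a power of $\lambda$, and there monotonicity can be proved for frequencies up to a small power $L$ of $\lambda$. Suppose that $|u|$ grows by a factor $e^y$ across a ball, rescaled to unit size, with $y\gg L$. Then $|u|$ is large on a tube of width about $L/y$. Each of about $y$ levels of $\log|u|$ gives a surface enclosing this tube. In dimension three the total area of these surfaces is about $y\cdot L/y=L$, up to powers of $\log y$. They are covered by balls on which $u$ either behaves like a Euclidean harmonic function or again grows fast. By recording the level of each ball, we absorb the contribution of the balls of the second kind.

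For \cref{thm-counter} we build an eigenfunction that is exponentially concentrated near a very thin but dense network. We then add a tiny background of essentially constant sign, which erases the nodal set away from the network. The error is supported where the eigenfunction is large, and is removed by a negligible change of the metric.

\section{Proof of \cref{thm-main}}

Throughout this section $X$ is as in \cref{thm-main} and $m=\cH^3$. We may assume that $K\le0$ and $\max|u|=1$. The letters $c,C$ denote absolute constants, $C_X$ a constant depending on $K,D,v$, and $\omega$ the volume of the unit ball of $\mathbb R^3$. Covering $Z(u)$ by small balls gives $\Per(\{u>0\})\le C\cH^2(Z(u))$. It is therefore enough to estimate the perimeter. We may assume that it is finite, and we denote by $P$ the perimeter measure of $\{u>0\}$.

For $B=B_r(x)$ we write $r(B)=r$, $tB=B_{tr}(x)$ and
\[
A(B)=\log\sup_B|u|\in[-\infty,0].
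\]
We call $B_R(o)$ \emph{$\delta$-regular} if $|K|R^2\le\delta$ and $m(B_r(x))\ge(1-\delta)\omega r^3$ for all $x\in B_R(o)$ and $r\le R$. We call it \emph{$\delta$-good} if moreover $\delta\le\varepsilon$ and $\lambda R^2\le\varepsilon$. Here $\varepsilon$ is a small absolute constant, fixed in the proof of \cref{pro-local}. We use the following known facts.

\begin{enumerate}[(a)]
\item\label{f:vol} The Bishop--Gromov inequality holds, and $m(B_r(x))\le(1+C|K|r^2)\omega r^3$ when $|K|r^2\le1$. Almost every point has density one. If $B_2(x_j)$ are $\delta_j$-regular and $\delta_j\to0$, then $B_1(x_j)$ converge to the Euclidean unit ball in the measured sense, \cite{DPG}. Balls support a $(1,1)$-Poincar\'e inequality without enlargement, and hence a relative isoperimetric inequality, \cite{Raj,HK}.

\item\label{f:ell} If $|K|r^2,\lambda r^2\le1$, then $\sup_{B_r}(u^2+r^2|\nabla u|^2)\le C\fint_{B_{2r}}u^2$. If also $u$ has no zero in $B_{2r}$, then $\sup_{B_r}|u|\le C\inf_{B_r}|u|$. Functions with bounded Laplacian satisfy the usual interior Lipschitz estimate, \cite{Jiang,Kell}, and the equation is stable under convergence of the spaces, \cite{AH}. If $2B$ is $\varepsilon$-good, the weak maximum principle gives $\sup_B|u|\le\sup_{\partial B}|u|+C\varepsilon\sup_B|u|$, so that $\sup_B|u|\le2\sup_{\partial B}|u|$.

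\item\label{f:boch} The Laplacian comparison for $d^2$ and the Bochner inequality with the Hessian term hold, and $\Delta=\operatorname{tr}\Hess$, \cite{Gigli1,Gigli2,Han}. There are cut-off functions with bounded Laplacian, \cite{MN}.

\item\label{f:chart} There is an absolute $\varepsilon_1>0$ such that, if $B_{10}(o)$ is $\varepsilon_1$-regular, there is a harmonic map $w:B_4(o)\to\mathbb R^3$ with $|\nabla w|\le C$ and $\int|\Hess w|^2\le C$, for which
\[
\Bigl(\fint_{B_r(x)}\langle\nabla w_i,\nabla w_j\rangle\Bigr)_{ij}\ge c\,r^{1/8}\,\mathrm{Id}\qquad\text{for }x\in B_1(o),\ r\le1.
\]
This follows from the transformation theorem for splitting maps and the growth bound on the transformation matrices, \cite{CJN}, \cite[Section 3]{BNS}.

\item\label{f:strat} The $1$-Lipschitz function $\varrho(x)=\sup\{r\le1: B_r(x)\text{ is $\varepsilon_1$-regular}\}$ satisfies $m(\{\varrho<r\})\le C_Xr^{7/4}$. This is the volume bound for the quantitative stratum of codimension two, \cite{CN,ABS}, combined with the fact that a ball close to a half-ball contains boundary points, \cite{BNS}.
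\end{enumerate}

We first need a polynomial rate for the volume of most balls. The use of harmonic maps for this purpose comes from \cite{BMS}.

\begin{lem}\label{lem-regular}
For $r\le r_0(K,D,v)$, the set of points $x$ such that $B_r(x)$ is not $r^{1/10}$-regular has measure at most $r^{11/10}$.
\end{lem}

\begin{proof}
Set $\delta_s(x)=(1-m(B_s(x))/\omega s^3)_+$. Suppose first that $B_{10}(o)$ is $\varepsilon_1$-regular. Let $w$ be as in \ref{f:chart} and let $\mathcal M$ be one plus the maximal function of $|\Hess w|$. Fix a point $x\in B_1(o)$ of density one and $r\le1/2$, and put $e(r)=r^{7/8}\mathcal M(x)$ and $d_x=d(x,\cdot)$.

Choose a matrix $T$ with $|T|^2\le Cr^{-1/8}$ such that the Gram matrix $G$ of the gradients of $\tilde w=T(w-w(x))$ has average $\mathrm{Id}$ on $B_{2r}(x)$. The Poincar\'e inequality gives $\fint_{B_{2r}(x)}|G-\mathrm{Id}|\le Ce(r)$. By the Bochner inequality, $\Delta G(\xi,\xi)\ge2KG(\xi,\xi)$ for every $\xi\in\mathbb R^3$. The mean value inequality for subsolutions then gives $G\le(1+Ce(r))\mathrm{Id}$ on $B_r(x)$. Hence $\varphi=|\tilde w|^2/2$ satisfies $|\nabla\varphi|\le(1+Ce(r))d_x$ on $B_r(x)$, and $\Delta\varphi=\operatorname{tr}G$.

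We test the last equation with $(r-d_x)_+$. For $V(r)=\int(r-d_x)_+\,\d m=\int_0^rm(B_t(x))\,\d t$ we obtain
\[
3V(r)\le\int_{B_r(x)}d_x\,\d m+Ce(r)r^4=rV'(r)-V(r)+Ce(r)r^4.
\]
Thus $(V/r^4)'\ge-Ce(r)/r$, and so $V(r)/r^4\ge\omega/4-Ce(r)$. By \ref{f:vol} it follows that $\delta_s(x)\le Ce(s)$ for $s\le1/4$. Therefore $\int_{B_1(o)}\delta_s^2\le Cs^{7/4}$.

In general, scaling, covering and \ref{f:strat} give, for $r\ge Cs$,
\[
\int_{\{r\le\varrho<2r\}}\delta_s^2\,\d m\le C(s/r)^{7/4}m(\{\varrho<3r\})\le C_Xs^{7/4}.
\]
The same bound holds on $\{\varrho<Cs\}$. Summing over dyadic $r$ we find $\int_X\delta_s^2\le C_Xs^{3/2}$. Hence $\delta_s(x)\le s^{1/8}$ outside a set of measure $C_Xs^{5/4}$. For such $x$ the Bishop--Gromov inequality shows that $B_{s^{9/8}}(x)$ is $Cs^{1/8}$-regular. We conclude by taking $s=r^{8/9}$.
\end{proof}

The next lemma replaces unique continuation in a limited range of frequencies. We use the approximation of $d^2/2$ from \cite{CC} and the Gaussian frequency of \cite{Poon}.

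\begin{lem}\label{lem-fat}
There is an absolute constant $L_0$ with the following property. Let $B_{201h}(p)$ be $\delta$-good, let $L_0\le L\le\delta^{-1/600}$, and suppose that
\[
\sup_{B_{201h}(p)}|u|\le e^L|u(p)|.
\]
Then for every $x\in\overline B_h(p)$ the ball $B_{2L^{-3}h}(x)$ contains a ball of radius $L^{-9/2}h$ on which $|u|\ge e^{-L^2}|u(p)|$.
\end{lem}

\begin{proof}
We may assume $u(p)\ne0$. Rescale so that $h=1$ and $\sup_{B_{201}(p)}|u|=1$. Balls without a specified center are centered at $x$.

\emph{Step 1.} There is a function $\varphi$ on $B_{50}$ with $\Delta\varphi=3$, $|\nabla\varphi|\le C$ and
\begin{equation}\label{e:phi}
\sup_{B_{50}}|\varphi-d_x^2/2|+\int_{B_{50}}\Bigl(\bigl||\nabla\varphi|^2-2\varphi\bigr|+|\Hess\varphi-g|\Bigr)\d m\le C\delta^{1/5},
\end{equation}
where $g$ is the metric tensor. Indeed, the measure $\mu=(3+C\delta)m-\Delta(d_x^2/2)$ is non-negative on $B_{200}$. Testing it with a radial cut-off function and using the volume bounds gives $\mu(B_{150})\le C\delta$. Let $\varphi$ solve $\Delta\varphi=3$ with $\psi=\varphi-d_x^2/2\in W^{1,2}_0(B_{150})$. Then $|\psi|\le C$ and $\Delta\psi=\mu-C\delta m$, so $\int\psi^2\le C\int|\nabla\psi|^2\le C\delta$. As $\psi$ is $C$-Lipschitz on $B_{120}$, we get $|\psi|\le C\delta^{1/5}$ on $B_{100}$. Moreover $f=|\nabla\varphi|^2-2\varphi$ satisfies $\int_{B_{100}}|f|\le C\delta^{1/2}$. By \ref{f:boch}, $\Delta f\ge2|\Hess\varphi-g|^2-C\delta$. Testing with a cut-off function with bounded Laplacian completes the proof of \eqref{e:phi}.

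\emph{Step 2.} Let $\eta$ be a Lipschitz cut-off function equal to $1$ on $B_{48}$ and supported in $B_{49}$. For $\beta\in[L,L^9]$ let $H,E,I,J$ be the integrals, against $\eta e^{-\beta\varphi}m$, of
\[
u^2,\qquad|\nabla u|^2,\qquad u\langle\nabla\varphi,\nabla u\rangle,\qquad\langle\nabla\varphi,\nabla u\rangle^2,
\]
respectively. Suppose that
\begin{equation}\label{e:H}
H(\beta)\ge e^{-500\beta}.
\end{equation}
We have $\varphi\ge1000$ outside $B_{47}$. Using \ref{f:ell} at scale $1/\beta$, we deduce that $(u^2+|\nabla u|^2)e^{-\beta\varphi}\le C\beta^5H$ on $B_{49}$.

Put $W=\eta e^{-\beta\varphi}\nabla\varphi$. We test the equation with $\eta e^{-\beta\varphi}u$, use $\int\Div(u^2W)=0$, and apply the Rellich identity
\[
\int|\nabla u|^2\Div W=2\int\nabla W(\nabla u,\nabla u)-2\lambda\int u\langle W,\nabla u\rangle.
\]
The latter holds since $u$ and $\varphi$ are Lipschitz with Hessian in $L^2$. By \eqref{e:phi} and $\delta^{1/5}\le\beta^{-13}$, we obtain, up to errors $O(\beta^{-7}H)$,
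\[
E-\lambda H=\beta I,\qquad\beta H'=-\tfrac32H-I,\qquad\beta E'=-\tfrac12E-\beta J-\lambda I.
\]
Hence $\cN=E/(\beta H)\le C\beta^4$ satisfies
\begin{equation}\label{e:freq}
-\beta\frac{H'}H=\cN+O(1),\qquad\beta\cN'=\frac{I^2}{H^2}-\frac JH+O(\beta^{-3})\le C\beta^{-3}.
\end{equation}

For $\beta\in[L,2L]$ we have $H\le C$, while \ref{f:ell} at $p$ gives $H\ge c\beta^{-3}e^{-2L-\beta}\ge e^{-4\beta}$. So $\cN(\beta_0)\le12L$ for some $\beta_0\in[L,2L]$. For $\beta\ge\beta_0$, as long as \eqref{e:H} holds, \eqref{e:freq} gives
\[
H(\beta)\ge e^{-8L}(\beta/L)^{-13L}\ge e^{-21\beta}.
\]
Therefore \eqref{e:H} persists up to $\beta=L^9$, and
\[
e^{-CL\log L}\le H(L^9)\le C\sup_{B_{L^{-3}}}u^2+Ce^{-L^3/2}.
\]
In particular $A(B_{L^{-3}})\ge-L^{5/4}$.

\emph{Step 3.} Among the radii $r_j=L^{-3}+jL^{-13/3}\le2L^{-3}$ there are two consecutive ones with $A(B_{r_{j+1}})\le A(B_{r_j})+1$, because $L^{4/3}\gg L^{5/4}$. Let $z$ be a maximum point of $|u|$ on $\overline B_{r_j}$. By \ref{f:ell}, $|u|\ge|u(z)|/2\ge e^{-L^2}$ on $B_{cL^{-13/3}}(z)\supset B_{L^{-9/2}}(z)$.
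\end{proof}

We call a ball $B$ \emph{steep} if $A(B)$ is finite and $A(10B)\ge A(B)+\Lambda_0$. The absolute constant $\Lambda_0$ is fixed in the next proof. We take it so large that, by the Harnack inequality, $u$ has a zero in $20B$ whenever $B$ is steep and $20B$ is $\varepsilon$-good. The first part of the next proof is a three circles argument as in \cite{Ding}.

\begin{lem}\label{lem-tame}
For every $\Lambda>0$ there is $\sigma=\sigma(\Lambda)>0$ such that the following holds if $\varepsilon\le\sigma$. Let $B_{4r}(z)$ be $\varepsilon$-good, with $u(z)=0$ and $-\infty<A(B_{2r}(z))\le A(B_r(z))+\Lambda$. Then there is a ball $T\subset B_r(z)$ with $r(T)\ge\sigma r$ and $P(T)\ge\sigma r^2$, such that no steep ball of radius at most $\sigma r$ has its center in $2T$.
\end{lem}

\begin{proof}
Write $Q(x,t)=\fint_{B_t(x)}u^2$. If $\varepsilon$ is smaller than an absolute constant and $B_{2t}(x)$ is $\varepsilon$-good, then
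\begin{equation}\label{e:circles}
Q(x,t)\le8Q(x,t/2)\quad\Longrightarrow\quad Q(x,t/2)\le8Q(x,t/4).
\end{equation}
Otherwise \ref{f:vol} and \ref{f:ell} produce a non-zero harmonic function on the Euclidean unit ball with $Q(0,1)\le8Q(0,1/2)$ and $Q(0,1/2)\ge8Q(0,1/4)$. For this function $Q(0,t)=\sum_{j\ge0} c_jt^{2j}$ with $c_j\ge0$. The two inequalities give $\sum c_j(1-8\cdot4^{-j})^2\le0$, which is impossible. Iterating \eqref{e:circles} and using \ref{f:ell}, we can fix an absolute $\Lambda_0$ so that the first inequality in \eqref{e:circles} excludes steep balls centered at $x$ of radius at most $t/80$.

If the lemma fails for a sequence $\sigma\to0$, we rescale to $r=1$ and $\sup_{B_1(z)}|u|=1$. We obtain in the limit a non-zero harmonic function on $B_2(0)\subset\mathbb R^3$ vanishing at $0$. By the Hopf lemma it has a zero $y\in B_{1/2}(0)$ with non-zero gradient. Affine functions satisfy $Q(x,t)\le4Q(x,t/2)$. So for some small $t$ we have $Q(x,t)\le5Q(x,t/2)$ on $B_{3t}(y)$, and each sign occupies a third of $B_t(y)$. Far along the sequence, the balls $T$ converging to $B_t(y)$ satisfy $P(T)\ge ct^2$, and the first inequality in \eqref{e:circles} holds on $2T$. This is a contradiction.
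\end{proof}

We now discretize. For each $s=(9/8)^j$, $j\in\mathbb Z$, fix a maximal $s/8$-separated set. Let $\cD$ be the family of all the balls $B_s(x)$ centered at its points, as $j$ varies. For every ball $B_\rho(y)$ there is $B_s(x)\in\cD$ \emph{attached} to it, in the sense that
\[
\rho\le s\le2\rho,\qquad d(x,y)\le\rho,\qquad B_\rho(y)\subset B_s(x)\subset B_{2\rho}(y).
\]
A ball of $\cD$ is \emph{active} if it is attached to a steep ball. The next lemma is the heart of the proof, and it is where dimension three is essential.

\begin{lem}\label{lem-children}
Let $R=101\cdot202$. There is an absolute constant $\Lambda_1$ with the following property. Let $B=B_s(x)$ be such that $RB$ is $\delta$-good. Let $Y\ge3$ and $\Lambda\ge\Lambda_1$ satisfy
\begin{equation}\label{e:hyp}
\max\{\Lambda,(\log Y)^{30}\}\le\delta^{-1/600},\qquad A(100B)\ge\max\{A(B),-Y\}+\Lambda.
\end{equation}
Then there are an integer $i\ge1$, a number $\tau$ and a finite family $\cF(B)$ of active balls such that
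\begin{equation}\label{e:gain}
\sum_{B'\in\cF(B)}r(B')^2\ge\Lambda^{1/20}i^3s^2,\qquad A(RB)\ge\tau+2^i.
\end{equation}
Moreover, each $B'=B_{s'}(x')\in\cF(B)$ satisfies $s'\le s/2$, $x'\in101B$, $A(B')\ge-Y$ and
\begin{equation}\label{e:levels}
\tau-2^{i+1}\le A(B')\le\tau,\qquad A\bigl(B_{s/(4i^2)}(x')\bigr)\le\tau.
\end{equation}
\end{lem}

\begin{proof}
Rescale so that $s=1$. Put $b=\max\{A(B),-Y\}$ and $a(r)=A(B_r(x))$. The function $a$ is continuous and non-decreasing on $[100,R]$.

\emph{Step 1: an annulus of stable growth.} Let $y_0=\sqrt\Lambda/2$. We claim that $a(R)\ge a(101)+y_0$. If not, we apply \cref{lem-fat} with $h=101$ and $L=y_0$ at a maximum point of $|u|$ on $\overline B_{101}(x)$. It gives $A(B)\ge a(101)-\Lambda/4$, contradicting \eqref{e:hyp}.

Thus $\min\{a(r)-b,\ a(R)-a(r)\}$ takes values in $[y_0,Y]$ for $r\in[100,101]$. We split $[100,101]$ into two intervals, according to which term is the minimum, and then split further according to the dyadic interval $[2^i,2^{i+1})$ containing the value. Since $\sum_{2^{i+1}>y_0}2i^{-2}<1$, one of the resulting intervals is longer than $i^{-2}$. Put $y=2^i\in[y_0/2,Y]$ and $\ell=i^{-2}$. We have found $[r-\ell,r]\subset[100,101]$ such that $\tau_0=a(r-\ell)$ and $\tau=a(r)$ satisfy
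\begin{equation}\label{e:stable}
\tau_0\ge b+y,\qquad\tau\le\tau_0+y,\qquad a(R)\ge\tau+y.
\end{equation}
Set $U=B_{r-\ell/2}(x)$ and $L=\min\{y^{1/3},\delta^{-1/600}\}$. By \eqref{e:hyp} we have $L\ge c\Lambda^{1/6}$ and $L\ge c\,i^{30}$. Both $i$ and $L$ are large when $\Lambda_1$ is large.

\emph{Step 2: the set where $|u|$ is large is not too thin.} Let $f\ge0$ be locally Lipschitz on $U$, with $f=0$ on $B_{1/2}(x)$ and $f=1$ on $U\cap\{|u|\ge e^{\tau_0-y/4}\}$. We claim that
\begin{equation}\label{e:capacity}
\int_U|\nabla f|\,\d m\ge\frac{cL}{y\,i^6}.
\end{equation}

Let $J=\lceil4y/L\rceil$, $h=\ell/(804J)$ and $r_j=r-\ell+201jh$ for $0\le j\le J$. By \eqref{e:stable}, at least half of the indices $j<J$ satisfy $a(r_{j+1})-a(r_j)\le L/2$. For each of them, \ref{f:ell} provides a point $p_j$ with $d(x,p_j)=r_j$ and $|u(p_j)|\ge e^{a(r_j)}/2$. So \cref{lem-fat} applies at $p_j$. We use it at every point of a maximal $5L^{-3}h$-separated subset of $B_h(p_j)$.

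In total we obtain at least $cJL^9$ balls $B_\zeta(z_n)$ of radius $\zeta=L^{-9/2}h$, on which $|u|\ge e^{\tau_0-1-L^2}\ge e^{\tau_0-y/4}$. They satisfy $B_{\ell/8}(z_n)\subset U$ and
\begin{equation}\label{e:frostman}
\sum_n\zeta^2\ge cJh^2\ge\frac{c\ell^2L}y,\qquad\sum_{n:\,z_n\in B_t(z)}\zeta^2\le Ct^2\quad\text{for all $z$ and all }t\ge\zeta.
\end{equation}
Indeed, since the $p_j$ lie on spheres that are $201h$ apart, the last sum is at most $C\zeta^2$ for $t\le L^{-3}h$, at most $Ct^3/h$ for $L^{-3}h\le t\le h$, and at most $Cth$ for $t\ge h$.

Applying the Poincar\'e inequality along the radii $t=2^{-j}\ell/8\ge\zeta$, of which there are at most $Ci$, we get
\[
1\le C\sum_tt^{-2}\int_{B_t(z_n)}|\nabla f|\,\d m+C\ell^{-3}\int_{B_{\ell/8}(z_n)}f\,\d m.
\]
We multiply by $\zeta^2$ and sum over $n$. By \eqref{e:frostman} and the inequality $\int_Uf\le C\int_U|\nabla f|$, this gives $c\ell^2L/y\le(i+\ell^{-1})\int_U|\nabla f|$, which proves \eqref{e:capacity}.

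\emph{Step 3: one separating surface for each level.} For $t\in(\tau_0-y,\tau_0-y/2)$ let $\rho_t$ be the distance from $\{|u|\ge e^t\}$. As $b<t<\tau_0$, we have $1\le\rho_t(x)\le101$. If $a(4\rho_t(x))<t+\Lambda_0$, then $\rho_{t'}(x)\ge4\rho_t(x)$ for all $t'\ge t+\Lambda_0$. Hence such levels $t$ form a set of measure at most $4\Lambda_0$. We discard them, and fix one of the remaining levels.

The function
\[
\Theta(z)=\Bigl(\log\max_{d(z,\cdot)\le10\rho_t(z)}|u|\Bigr)-t\quad\text{if }\rho_t(z)>0,\qquad\Theta(z)=0\quad\text{if }\rho_t(z)=0,
\]
is continuous. If $z\in B_{1/2}(x)$, then $\rho_t(z)\ge\rho_t(x)/2$. Thus $B_{10\rho_t(z)}(z)\supset B_{4\rho_t(x)}(x)$, and $\Theta(z)\ge\Lambda_0$.

For $z$ in the compact set $\Sigma=\overline U\cap\{\Theta=\Lambda_0\}$, the ball $B_z=B_{\rho_t(z)}(z)$ has $A(B_z)=t$ and $A(10B_z)=t+\Lambda_0$, so it is steep. Let $\cF_t$ be the family of the balls of $\cD$ attached to these balls. It is finite, it covers $\Sigma$, and
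\begin{equation}\label{e:leveltest}
t\le A(B')\le t+\Lambda_0\qquad\text{for }B'\in\cF_t.
\end{equation}
We claim that $\sum_{\cF_t}r(B')^2\ge cL/(yi^6)$. Suppose first that some $2B'$ meets $B_{1/2}(x)$. Since $\rho_t\ge1/2$ on that ball, we have $r(B')\ge1/12$, and the claim is clear. Otherwise, take $r(B')^{-1}$-Lipschitz cut-off functions equal to $1$ on $B'$ and to $0$ outside $2B'$. Define $f$ to be their maximum on $U\cap\{\Theta\ge\Lambda_0\}$, and $f=1$ on $U\cap\{\Theta<\Lambda_0\}$. Since $f=1$ near $\Sigma$, it is locally Lipschitz. It is admissible in Step 2, and $\int_U|\nabla f|\le C\sum_{\cF_t}r(B')^2$. The claim follows.

\emph{Step 4: conclusion.} We integrate the claim in $t$. By \eqref{e:leveltest}, the union of the families $\cF_t$ satisfies $\sum r(B')^2\ge cLi^{-6}$. The balls with radius larger than $\ell/4$ contribute at most $C/\ell=Ci^2$, because there are at most $Cs'^{-3}$ of each radius $s'$. If $\Lambda_1$ is large, then $cLi^{-6}-Ci^2>\Lambda^{1/20}i^3$. Hence finitely many of the remaining balls satisfy \eqref{e:gain}, and we let them form $\cF(B)$. Their centers are within distance $\ell/4$ of $\overline U$, so $B_{\ell/4}(x')\subset B_r(x)$. The other assertions follow from \eqref{e:stable} and \eqref{e:leveltest}.
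\end{proof}

\begin{pro}\label{pro-local}
If $\Lambda_1$ is large enough and $\varepsilon$ is small enough, then under the assumptions of \cref{lem-children} we have $P(RB)\ge c\Lambda^{1/20}s^2$.
\end{pro}

\begin{proof}
Call an active ball $B'$ \emph{wild} if $A(100B')\ge A(B')+\Lambda_1$, and \emph{tame} otherwise. Let $\cG$ be the smallest family that contains $\cF(B)$ and contains $\cF(B')$ for each wild $B'\in\cG$. Here $\cF(B')$ is given by \cref{lem-children} with $\Lambda=\Lambda_1$. The radii are at least halved in each generation, so the centers stay in $202B$, and $RB'\subset RB$. Thus the lemma always applies. Each $B'\in\cG$ has $A(B')\ge-Y$, and $21B'$ contains a zero of $u$. As $u$ is Lipschitz, the radii are bounded below, and $\cG$ is finite.

\emph{Wild balls.} Fix $B'\in\cG$, with center $x'$, and an integer $i$. Consider the wild balls $B_1,B_2,\ldots\in\cG$ with $B'\in\cF(B_j)$ for which \cref{lem-children} gives this value of $i$. Let $\tau_j$ be the corresponding numbers. If $2Rr(B_2)\le r(B_1)/(4i^2)$, then $RB_2\subset B_{r(B_1)/(4i^2)}(x')$. In this case \eqref{e:gain} and \eqref{e:levels} give
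\[
\tau_2+2^i\le A(RB_2)\le\tau_1.
\]
But all the $\tau_j$ lie in $[A(B'),A(B')+2^{i+1}]$. Therefore the radii $r(B_j)$ lie in at most three intervals of the form $[t,8Ri^2t]$. For each radius there are at most $C$ balls, since $x'\in101B_j$. So there are at most $Ci$ balls $B_j$. Summing \eqref{e:gain} we obtain
\begin{equation}\label{e:wild}
\sum_{\cG,\text{ wild}}r(B')^2\le\Lambda_1^{-1/20}\Bigl(\sum_{i\ge1}\frac{Ci}{i^3}\Bigr)\sum_{\cG}r(B')^2\le\frac12\sum_{\cG}r(B')^2,
\end{equation}
provided that $\Lambda_1$ is large. This fixes $\Lambda_1$, and we take $\varepsilon\le\sigma(\Lambda_1)$.

\emph{Tame balls.} If $B'\in\cG$ is tame, we apply \cref{lem-tame} at a zero $z\in21B'$, with $r=22r(B')$. This is possible because $B'\subset B_r(z)$ and $B_{2r}(z)\subset100B'$. We get a ball $T(B')\subset43B'$ with $P(T(B'))\ge c\,r(B')^2$. Suppose that $T(B')$ meets $T(B'')$ and that $r(B'')/r(B')$ is smaller than a suitable absolute constant. Then a steep ball to which $B''$ is attached has its center in $2T(B')$ and radius at most $\sigma r$, which is excluded. So intersecting balls $T(B')$ have comparable radii, and hence they have bounded overlap. Together with \eqref{e:gain} and \eqref{e:wild}, this gives
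\[
\Lambda^{1/20}s^2\le\sum_{\cG}r(B')^2\le2\sum_{\cG,\text{ tame}}r(B')^2\le CP(RB).\qedhere
\]
\end{proof}

It remains to check that $Y$ can be taken polynomial in $\lambda$.

\begin{proof}[Proof of \cref{thm-main}]
We may assume that $P(X)\le\sqrt\lambda\,m(X)$. All the estimates below hold for $\lambda\ge\lambda_0(K,D,v)$.

\emph{Step 1: a lower bound on the amplitude.} Let $s=\lambda^{-\gamma}$, where $\gamma$ is a large absolute constant, and put
\[
\delta=(2Rs)^{1/10},\qquad\Lambda=\delta^{-1/600},\qquad Y=s^{-4}.
\]
Cover $X$ by the balls $B$ of radius $s$ centered at a maximal $s/2$-separated set. Call $B$ \emph{bad} if $RB$ is not $\delta$-regular, or if the conclusion of \cref{pro-local} holds for it. In the first case, no ball $B_{2Rs}(z)$ with $z\in B$ is $\delta$-regular. So by \cref{lem-regular} and bounded overlap,
\begin{equation}\label{e:bad}
\sum_{B\text{ bad}}s^2\le C_X\bigl(s^{1/10}+\Lambda^{-1/20}P(X)\bigr)\le\lambda^{-2},
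\end{equation}
if $\gamma$ is large enough.

There are at most $C_Xs^{-3}$ balls in the cover. Hence there is $b\in[-Y,-\Lambda-1]$ such that none of the numbers $A(B)$ lies in $(b,b+\Lambda)$. Let $\Omega$ be the union of the balls with $A(B)\ge b+\Lambda$. It contains $\{|u|\ge1/2\}$, so $m(\Omega)\ge C_X^{-1}\lambda^{-3/2}$ by \ref{f:ell}.

A point outside $\Omega$ but within distance $s$ of it lies in a ball $B$ of the cover with $A(B)\le b$ and $A(100B)\ge b+\Lambda$. By \cref{pro-local} this ball is bad. Thus $f=(1-\dist(\cdot,\Omega)/s)_+$ satisfies $\int|\nabla f|\le C\lambda^{-2}$ by \eqref{e:bad}. The Poincar\'e inequality on $X$ gives
\[
\min\{m(\Omega),\,m(\{f=0\})\}\le C_X\lambda^{-2},
\]
and so $m(\{f=0\})\le C_X\lambda^{-2}$. Consequently every ball $B$ of radius $r=R^{-1}\sqrt{\varepsilon/\lambda}$ contains one of the balls forming $\Omega$. In particular $A(B)\ge-Y$.

\emph{Step 2: summation.} Every ball of radius $C_0\lambda^{-1/2}$ contains a zero of $u$, where $C_0\ge1$ is absolute. Indeed, on a ball without zeros the first Dirichlet eigenvalue is at least $\lambda$, and by doubling it is at most $C$ divided by the square of the radius.

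Put $\delta'=(2C_0\lambda^{-1/2})^{1/10}$. By \cref{lem-regular} there are at least $c\lambda^{3/2}m(X)$ disjoint $\delta'$-regular balls of radius $2C_0\lambda^{-1/2}$. In each of them we find a ball $B=B_r(z)$ with $u(z)=0$, such that $RB$ is $\delta'$-good and is contained in it. Note that $\max\{\Lambda_1,(\log Y)^{30}\}\le(\delta')^{-1/600}$.

If $A(100B)\ge A(B)+\Lambda_1$ we apply \cref{pro-local}, and otherwise we apply \cref{lem-tame}. In both cases $P(RB)\ge cr^2\ge c/\lambda$. Summing over the balls gives $P(X)\ge c\sqrt\lambda\,m(X)$.
\end{proof}

\section{Proofs of \cref{cor-main} and \cref{thm-counter}}

\begin{proof}[Proof of \cref{cor-main}]
Only the range $\lambda\le\lambda_0$ remains. If $\max|u|=1$, then $u$ is $C_X$-Lipschitz, so $\int|u|\ge C_X^{-1}$. Since $\int u=0$, both $\{u>0\}$ and $\{u<0\}$ have measure at least $C_X^{-1}$. The isoperimetric inequality on $X$ gives $\Per(\{u>0\})\ge C_X^{-1}$, which suffices.
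\end{proof}

For \cref{thm-counter} we need three facts. We denote by $g_0$ and $\Delta_0$ the round metric and the Laplacian of $S^n$.

\begin{enumerate}[(i)]
\item\label{g:warp} Let $h,\phi,\psi$ be functions on $S^n\times S^2$ with $(n-2)h+2\phi+q\psi=0$. On $M=S^n\times S^2\times S^q$ consider
\begin{equation}\label{e:metric}
g=e^{2h}g_0+k^{-2}e^{2\phi}g_{S^2}+t^2e^{2\psi}g_{S^q},
\end{equation}
where $k,t>0$. Its volume is a constant multiple of $e^{2h}$ times the product measure. For functions on $S^n\times S^2$,
\begin{equation}\label{e:laplacian}
e^{2h}\Delta_gu=\Delta_0u+\Div_{S^2}(V\nabla u),\qquad V=k^2e^{2h-2\phi}.
\end{equation}
Suppose that $h,\phi,\psi$ depend only on the point of $S^n$. Then in the formulas for conformal changes and warped products the Hessian terms cancel. The Ricci tensor is block diagonal, and on $TS^n$ it equals
\begin{equation}\label{e:ric}
(n-1-\Delta_0h)g_0-(n-2)\,\d h^2-2\,\d\phi^2-q\,\d\psi^2.
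\end{equation}
Its eigenvalues on $TS^2$ and on $TS^q$ are, respectively,
\begin{equation}\label{e:ricfibre}
k^2e^{-2\phi}-e^{-2h}\Delta_0\phi,\qquad(q-1)t^{-2}e^{-2\psi}-e^{-2h}\Delta_0\psi.
\end{equation}
This combines the collapsing warped products of \cite{Lott} with the use of time changes to improve curvature bounds, \cite{HS,CMT}.

\item\label{g:bubble} For $y\in S^n\subset\mathbb R^{n+1}$ and $r>0$, the function $\Gamma_{y,r}(x)=(1+|x-y|^2/r^2)^{-(n-2)/2}$ satisfies $\Delta_0\Gamma_{y,r}\le\frac{n(n-2)}4\Gamma_{y,r}$. Indeed, it is the conformal factor of a metric of positive constant curvature.

\item\label{g:rice} If $\Psi:M^N\to\mathbb R^5\setminus\{0\}$ is smooth, the Kac--Rice formula, \cite{AW}, gives
\[
\fint_{S^4}\cH^{N-1}(\{\langle p,\Psi\rangle=0\})\,\d p\le C\int_M\frac{|\nabla\Psi|}{|\Psi|}\,\d\vol.
\]
\end{enumerate}

\begin{proof}[Proof of \cref{thm-counter}]
Write $N=n+2+q$ with $q\in\{n,n+1\}$. We take $n$ large and then let $k\to\infty$. Constants $C$ are absolute, while $c_n,C_n$ depend on $n$. We set
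\[
a=\frac1{20n},\qquad\kappa=\frac1{\sqrt{160n}},\qquad e_k=k^{-1/20},\qquad W=k^{(1-\kappa)/\kappa},
\]
so that $a=8\kappa^2$ and $kW^{-\kappa}=k^\kappa$. We abbreviate $\epsilon=e_k$. A quantity is called \emph{polynomial} if it is bounded by a power of $k$ whose exponent may depend on $n$.

\emph{Step 1: the metric.} Let $X_1\subset S^n$ be a maximal $4\epsilon$-separated set, and let $X_2$ be obtained by moving each of its points a distance $\epsilon$. Then $\dist(X_1,X_2)\ge\epsilon$. Join every point of $X_1\cup X_2$ to a fixed point $o$ by a minimizing geodesic. Let $S$ consist of the endpoints and of points spaced $\epsilon^{10}$ apart along these geodesics, so that $\#S\le C_n\epsilon^{-n-10}$. Put $r_0=k^{-200\kappa}$ and
\[
\Gamma_o=W\Gamma_{o,r_0},\qquad\Gamma_S=W\sum_{y\in S}\Gamma_{y,\epsilon^{10}},\qquad w=\Bigl(\frac1W+\frac1{1+\Gamma_o+\Gamma_S}\Bigr)^{-1}.
\]
Then $1/2\le w\le W$. Since $w$ is an increasing concave function of $1+\Gamma_o+\Gamma_S$ vanishing at zero, \ref{g:bubble} gives $\Delta_0w\le n^2w/4$. Using $1/\kappa=160\kappa n$, we see that for large $n$
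\begin{equation}\label{e:tails}
\Gamma_S\le1\ \text{ where }\dist(\cdot,S)\ge\epsilon^8,\qquad\Gamma_o\le1\ \text{ outside }B_{k^{-30\kappa}}(o).
\end{equation}

Define $g$ by \eqref{e:metric} with $h=a\log w$ and $\phi=\kappa\log w$. For large $n$,
\[
(n-2)a^2+2\kappa^2+\frac{((n-2)a+2\kappa)^2}q\le\frac a{20}+\frac a4+\frac a5<a.
\]
Since $-\Delta_0h\ge a|\nabla\log w|^2-n/80$, the tensor \eqref{e:ric} is at least $ng_0/2$. The first quantity in \eqref{e:ricfibre} is at least $k^{2\kappa}-C_n\ge1$. We let $t$ be a large negative power of $k$, so that the second quantity is at least $1$ and $te^\psi\le1$. Finally, $1/2\le e^{2h}\le k^{16\kappa}$. In conclusion,
\begin{equation}\label{e:geometry}
\Ric_g\ge k^{-16\kappa}g,\qquad2\le\diam(M,g)\le k^{C\kappa}.
\end{equation}
Moreover $g$, $g^{-1}$ and their derivatives of any fixed order are polynomial.

\emph{Step 2: a concentrated eigenfunction.} Let $\lambda$ be the first eigenvalue of the problem
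\[
-\Delta_0F+2VF=\lambda e^{2h}F\qquad\text{on }S^n,
\]
with eigenfunction $F>0$ normalized by $\max F=1$. We have $w\le W$ everywhere and $w\ge c_nW$ on $B_{r_0}(o)$, so the Rayleigh quotient gives
\begin{equation}\label{e:lambda}
k^{2\kappa}\le\lambda\le k^{C\kappa}.
\end{equation}
Write the equation as $\Delta_0F=QF$, with $Q=w^{2a}(2k^2w^{-2\kappa}-\lambda)$. Since $|Q|\le Ck^2$, the Harnack inequality and the gradient estimate give $|\nabla\log F|\le C_nk$. Likewise, $|\nabla\log F|\le C_n\epsilon^{-10}$ at the center of any ball of radius $\epsilon^{10}$ on which $|Q|\le k^{C\kappa}$. This applies along the geodesics of Step 1, near which $w\ge c_nW$.

Let $x_*$ be a maximum point of $F$, so that $2k^2w(x_*)^{-2\kappa}\le\lambda$. If $\dist(x_*,S)\le\epsilon^8$, then $F\ge\exp(-C_nk\epsilon^8)$ at a point of $S$. Otherwise \eqref{e:tails} gives $\Gamma_o(x_*)\ge w(x_*)/2$. In that case $w\ge c_nw(x_*)$, and hence $|Q|\le k^{C\kappa}$, in the $\epsilon^{10}$-neighborhood of a minimizing geodesic from $x_*$ to $o$. Since $k\epsilon^8=\epsilon^{-12}$, in both cases
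\begin{equation}\label{e:Flower}
F\ge\exp(-C_n\epsilon^{-12})\qquad\text{where }\dist(\cdot,S)\le\epsilon^{10}.
\end{equation}

Let $\Omega=\{\dist(\cdot,S)<2\epsilon^7\}\cup B_{2k^{-30\kappa}}(o)$. For large $n$ its volume is at most $k^{-2}$. If $x\notin\Omega$, then \eqref{e:tails} gives $w\le3$, and thus $Q\ge k^2$, on $B_{\epsilon^7}(x)$. Comparison with a radial barrier yields
\begin{equation}\label{e:Fupper}
F\le C_n\exp(-c_nk\epsilon^7)=C_n\exp(-c_n\epsilon^{-13})\qquad\text{outside }\Omega.
\end{equation}
We fix the intermediate level $\theta=\exp(-\epsilon^{-25/2})$.

\emph{Step 3: the background.} For $j=1,2$ we construct a smooth function $v_j$ on $S^n$, with polynomial derivatives, such that $(\Delta_0+\lambda e^{2h})v_j$ is supported within distance $\epsilon^{10}$ of $X_j$ and
\begin{equation}\label{e:v}
v_j\ge\tfrac12\ \text{ where }\dist(\cdot,X_j)\ge\tfrac\epsilon2,\qquad\|\nabla v_j\|_{L^1}\le k^{C\kappa}\epsilon^{1/2}.
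\end{equation}
As in \cite{CioMur}, many small sinks will cancel the term of order zero.

For $z\in X_j$ let $C_z$ be its Voronoi cell. Let $\chi_z\le C_n\epsilon^{-10n}$ be a smooth probability density supported in $B_{\epsilon^{10}}(z)$, with polynomial derivatives. Put
\[
\Pi f=\sum_{z\in X_j}\Bigl(\int_{C_z}f\Bigr)\chi_z,\qquad\varpi=\Bigl(\frac\epsilon{\dist(\cdot,X_j)}\Bigr)^{n-2}.
\]
Then $\varpi\ge c_n$ and $\int_{C_z}\varpi\le C_n\epsilon^n$. Let $G$ be the Green operator of $-\Delta_0$. We claim that
\[
|f|\le\varpi\quad\Longrightarrow\quad|G(f-\Pi f)|\le C_n\epsilon\,\varpi.
\]
Indeed, $f-\Pi f$ has mean zero on each cell. So a cell with $|x-z|\ge20\epsilon$ contributes at most $C_n\epsilon^{n+1}|x-z|^{1-n}$ at the point $x$, and these terms add up to at most $C_n\epsilon$. Each of the at most $C_n$ remaining cells contributes at most $C_n\epsilon^n|x-z|^{2-n}\le C_n\epsilon^2\varpi(x)$.

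Since $\lambda e^{2h}\le k^{C\kappa}\ll\epsilon^{-1}$, a Neumann series solves
\[
v_j=1+G(\mathrm{Id}-\Pi)(\lambda e^{2h}v_j),\qquad|v_j-1|\le k^{C\kappa}\epsilon\,\varpi.
\]
Then $(\Delta_0+\lambda e^{2h})v_j=\Pi(\lambda e^{2h}v_j)$. By elliptic regularity, $v_j$ is smooth with polynomial derivatives. The first bound in \eqref{e:v} is clear. The second follows from the interpolation inequality
\[
\|\nabla v_j\|_{L^1}\le C_n\bigl(\epsilon^{-1/2}\|v_j-1\|_{L^1}+\epsilon^{1/2}\|\Delta_0v_j\|_{L^1}\bigr).
\]

\emph{Step 4: a small nodal set.} For $x\in S^n$ and $\xi\in S^2\subset\mathbb R^3$ let
\[
\Psi(x,\xi)=\bigl(F(x)\xi,\ \theta v_1(x),\ \theta v_2(x)\bigr)\in\mathbb R^5.
\]
By \eqref{e:v}, $\max\{v_1,v_2\}\ge1/2$ everywhere, so $|\Psi|\ge c(F+\theta)$. Also, $|\nabla\Psi|_g\le C_n(kF+\theta|\nabla v_1|+\theta|\nabla v_2|)$. Hence, by \eqref{e:Fupper} and \eqref{e:v}, for large $n$ we have
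\[
\fint_M\frac{|\nabla\Psi|_g}{|\Psi|}\,\d\vol_g\le k^{C\kappa}\Bigl(k\vol_{g_0}(\Omega)+k\theta^{-1}e^{-c_n\epsilon^{-13}}+\epsilon^{1/2}\Bigr)\le k^{-1/50}.
\]
We apply \ref{g:rice}, restricting to those $p$ whose component in $\mathbb R^3$ has length at least $1/2$. We find a function $u=FY+\theta v$ with
\begin{equation}\label{e:small}
\cH^{N-1}_g(Z(u))\le Ck^{-1/50}\vol_g(M).
\end{equation}
Here $Y=\langle\xi_0,\xi\rangle$ for a unit vector $\xi_0$, and $v$ is a linear combination of $v_1,v_2$ with coefficients in $[-2,2]$. Since $\Delta_{S^2}Y=-2Y$, we have
\[
\Delta_0u+V\Delta_{S^2}u+\lambda e^{2h}u=\theta f,\qquad f=(\Delta_0+\lambda e^{2h})v.
\]

\emph{Step 5: removing the error.} The bound \eqref{e:Flower} holds on a neighborhood of the support of $f$. There we define
\[
Y_0=-\frac{\theta v}F,\qquad\alpha=-\frac{\theta f}{F(1-3Y_0^2)},
\]
and we extend $\alpha$ and $\alpha Y_0$ by zero. By the choice of $\theta$, these functions and their derivatives are $O(k^{-j})$ for every $j$. We have $u=F(Y-Y_0)$ and $\Div_{S^2}(Y\nabla Y)=1-3Y^2$. Therefore
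\[
\Div_{S^2}(\alpha Y\nabla u)+3\alpha(Y+Y_0)u=\alpha F(1-3Y_0^2)=-\theta f.
\]
Define $\tilde h,\tilde\phi,\tilde\psi$ on $S^n\times S^2$ by
\[
\lambda e^{2\tilde h}=\lambda e^{2h}+3\alpha(Y+Y_0),\qquad k^2e^{2\tilde h-2\tilde\phi}=V+\alpha Y,\qquad(n-2)\tilde h+2\tilde\phi+q\tilde\psi=0,
\]
and let $\tilde g$ be the corresponding metric \eqref{e:metric}. By \eqref{e:laplacian}, $\Delta_{\tilde g}u=-\lambda u$ holds exactly.

The difference $\tilde g-g$ is $O(k^{-j})$ in $C^2$ for every $j$. By \eqref{e:geometry} and the polynomial bounds of Step 1, $\Ric_{\tilde g}>0$. Moreover \eqref{e:small} holds for $\tilde g$ with a larger constant, and $1\le\diam(M,\tilde g)\le k^{C\kappa}$.

Let $M_k$ be $(M,\tilde g)$ rescaled to unit diameter, and let $u_k=u$. By \eqref{e:lambda}, its eigenvalue satisfies $k^{2\kappa}\le\lambda_k\le k^{C\kappa}$. Hence, for $n$ large,
\[
\frac{\cH^{N-1}(Z(u_k))}{\vol(M_k)}\le k^{C\kappa-1/50}\le k^{-1/60}\le\lambda_k^{-c/\kappa}\le\lambda_k^{-c\sqrt N}.\qedhere
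\]
\end{proof}

\end{document}
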